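# Cherenkov Friction in a Three-Dimensional Gross–Pitaevskii Condensate

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider a classical tracer particle in a three-dimensional Bose–Einstein condensate governed by the full nonlinear Gross–Pitaevskii equation. The particle may have any mass and any initial speed, and the Fourier transform of its potential is assumed to have no zeros. The gas starts near its ground state, or near any localized axially symmetric state. We prove that, for a small coupling constant, the velocity of the particle converges to a limit strictly below the speed of sound. The condensate splits into a traveling wave attached to the particle and a free sound wave.

## 1. Physical Background and the Equations of the G-Model

A body moving through a superfluid faster than sound radiates, and should therefore slow down. Fröhlich, Gang and Soffer [6] proposed to derive this friction from the Hamiltonian mean-field equations of a particle in a Bose gas. We take a contact interaction between the atoms, no external force, and units in which the speed of sound is 1. The equations are then
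$$
i\partial_t\psi=-\Delta\psi+\tfrac12(|\psi|^2-1)\psi+gW^{X_t}\psi,\qquad M\dot v_t=g^{-1}\!\int\nabla W^{X_t}\,(|\psi|^2-1)\,dx .
$$
Here $X_t\in\mathbb R^3$ is the position of the particle, $v_t=\dot X_t$, $f^X:=f(\cdot-X)$, and $\psi\to1$ at infinity. The constant $M>0$ is the mass divided by the density parameter $\rho_0$ of [5]. With $\psi=1+g\beta$ the system becomes
$$
i\partial_t\beta=-\Delta\beta+(n+W^{X_t})(1+g\beta),\qquad M\dot v_t=2\int n\,\nabla W^{X_t},\qquad n:=\operatorname{Re}\beta+\tfrac g2|\beta|^2. \tag{1.1}
$$
In the terminology of [5], this is the *G-model* if $g\ne0$. For $g=0$ it is the *E-model*, or Bogolubov limit, whose field equation is linear.

The earlier results concern linear field equations. The ideal gas is treated in [7, 3], and subsonic motion in the E-model in [2, 4]. Fröhlich and Gang [5] proved that in the E-model a particle of initial speed between $1.1$ and $10$ slows down to the speed of sound. They assume that $\rho_0$ is small and that $W$ is $(-\Delta)^s$ of a localized function, with $s\ge\frac34$, so that $\int W=0$. Léger [14] allowed all initial velocities, in dimension five and for $s>\frac14$. Both papers leave the G-model open.

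We prove that Cherenkov friction persists in the three-dimensional G-model, for potentials with $\int W\neq0$. There are two difficulties.

First, the field equation has quadratic terms. Even without the particle, the scattering theorems of [11, 9] use weights or angular regularity, and a moving source interferes with both.

Second, the traveling waves degenerate at the speed of sound. We show that the particle cannot linger there: it crosses the sound barrier, in contrast with the behavior found in [5] for $\int W=0$.

Section 2 states the theorem and reduces it to two propositions. The first is proven in Sections 3 and 4, the second in Sections 5 and 6. Section 7 and the appendices contain the proofs of the remaining lemmas.

*Notations.* We write $f_1,f_2$ for the real and imaginary parts of a field $f$. We put $\langle x\rangle=(1+|x|^2)^{1/2}$, $a_\pm=\max(\pm a,0)$ and $\langle f,h\rangle=\int f\bar h$. The Fourier transform is unitary, and $P_N$ are radial Littlewood–Paley projections. For a rotation $R$ by an angle $\vartheta\in[0,\pi]$ we set $|R|=\vartheta/\pi$ and $\delta_Rf=f\circ R-f$. The operators
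$$
Q=(1-\Delta)^{-1},\qquad U=(-\Delta Q)^{1/2},\qquad L=(1-\Delta)U
$$
and their symbols are denoted by the same letters; thus $L=|\xi|\langle\xi\rangle$. Both $Q$ and $U$ are convolutions with finite radial measures [16, Ch. V, §3].

## 2. The Main Result and the Plan of Its Proof

**Theorem 2.1.** *Let $M>0$, and assume the following.*

*(A) $W$ is a real, radial Schwartz function, and $\hat W$ has no zeros.*

*(B) $\bar v\in\mathbb R^3$ is arbitrary, and $\bar\beta$ is a Schwartz function invariant under the rotations about a line containing $0$ and $\bar v$.*

*Then there is $\varepsilon_0>0$ with the following property. If $X_0=0$ and*
$$
|g|+|v_0-\bar v|+\|\langle x\rangle(\beta(0)-\bar\beta)\|_{H^3}\le\varepsilon_0,
$$
*then the solution of (1.1) exists for all $t\geq0$, and:*

*(1) $\dot v\in L^2(0,\infty)$, and $v_t$ converges to a limit $v_\infty$ with $|v_\infty|<1$.*

*(2) Let $S_{v_\infty}$ be the traveling-wave profile of Lemma 2.2. Then $\|\beta(t)-S_{v_\infty}^{X_t}\|_\infty\to0$. Moreover, there is a finite-energy solution of $i\partial_t\beta_+=-\Delta\beta_++\operatorname{Re}\beta_+$ such that*
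$$
\|\beta(t)-S_{v_\infty}^{X_t}-\beta_+(t)\|_{\mathcal E}\to0,\qquad\text{where }\ \|f\|_{\mathcal E}^2:=\|\nabla f\|_2^2+\|f_1\|_2^2 .
$$

A Gaussian satisfies (A), and the ground state $\bar\beta=0$ satisfies (B). In the latter case, by compactness, one $\varepsilon_0$ serves for all initial velocities in a given bounded set. The actual initial state need not be symmetric. The proof gives no explicit value of $\varepsilon_0$, and it says nothing about large $g$.

We use the normal form of Gustafson, Nakanishi and Tsai [10]:
$$
y:=U^{-1}\big(\beta_1+\tfrac g2Q|\beta|^2\big)+i\beta_2,\quad\text{so that}\quad \beta=Vy-\tfrac g2Q|\beta|^2,\qquad Vy:=Uy_1+iy_2. \tag{2.1}
$$
We have $Ly_1=n-\Delta\beta_1$ and $\partial_tn=-\nabla\cdot(\nabla\beta_2+g\beta_1\nabla\beta_2-g\beta_2\nabla\beta_1)$. These identities turn the field equation into
$$
i\partial_ty=Ly+W^{X_t}+g\mathcal N(\beta), \tag{2.2}
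$$
$$
\mathcal N(\beta)=(n+W^{X_t})\beta_1-iL^{-1}\nabla\cdot\Big((\beta_1+n)\nabla\beta_2+\tfrac g2\beta_2\nabla|\beta|^2+\nabla(W^{X_t}\beta_2)\Big).
$$

**Bounded time intervals.** System (1.1) is semilinear in $\mathbb R^6\times H^2$, with a locally Lipschitz nonlinearity that is polynomial in $g$. Its solutions therefore depend on $g$ and on the data in a locally Lipschitz way. They continue as long as $\|\beta\|_\infty$ is bounded, and they are global if $g=0$. By Duhamel's formula for (2.2), the same continuity holds for $y$ in $H^2$. Set
$$
\|f\|_*:=\|f\|_{H^2}+\sup_R|R|^{-1}\|\delta_Rf\|_{H^2}.
$$
Hardy's inequality and the identity $x\wedge\nabla f=-\nabla\wedge(xf)$ give $\|U^{-1}f\|_*\lesssim\|\langle x\rangle f\|_{H^3}$. Thus $\|\beta(0)\|_*+\|y(0)\|_*$ is bounded for the data in Theorem 2.1. Since a rotated solution is again a solution, Lipschitz dependence propagates such a bound over bounded time intervals.

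Throughout the paper, $p=200$ and $p'$ is the dual exponent.

**Lemma 2.2.** *Let $c<1$. For small $|g|$ and $|v|\le c$, system (1.1) has a traveling wave $X_t=vt$, $\beta=S_v^{vt}$, $y=Y_v^{vt}$. The functions $S_v,Y_v\in H^8$ and $UY_v,\operatorname{Re}S_v,\nabla S_v\in W^{7,p'}$ depend smoothly on $(v,g)$, and $Y_v\circ R=Y_{R^{-1}v}$. For $g=0$, $Y_v$ is the function $Y^0_v$ with $\hat Y^0_v=-\hat W/(L-v\cdot\xi)$.*

The proof is in Appendix A.

Given $v_*$ with $|v_*|<1$, put $c=(1+|v_*|)/2$. We call a path $\Gamma$ *slow* if $|\dot\Gamma|\le c$. The following seminorm measures the future effect of a wave $f$ on a slow particle starting at the origin:
$$
\mathcal I(f):=\sup\Big(\big\|\langle Ue^{-itL}f,\nabla W^{\Gamma_t}\rangle\big\|_{L^2(0,\infty)}+\big\|\langle Ue^{-itL}f,(\nabla Y_u^0)^{\Gamma_t}\rangle\big\|_{L^\infty(0,\infty)}\Big).
$$
The supremum is over slow paths with $\Gamma_0=0$ and over $|u|\le c$. Estimate (7.3) below implies that
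$$
\|\langle e^{-itL}f,\phi^{\Gamma_t}\rangle\|_{L^2_t}\lesssim\|f\|_2\|\phi\|_{W^{2,p'}}. \tag{2.3}
$$
In particular, $\mathcal I(f)\lesssim\|\nabla f\|_2$.

**Proposition 2.3.** *Let $|v_*|<1$ and $A_0\ge1$. There is $\delta>0$, and for each $A\ge1$ there is $g_0>0$, such that the following holds. Let $|g|\le g_0$, let $X_0$ be arbitrary, and put $w_0=y(0)-Y_{v_0}^{X_0}$. If*
$$
|v_0-v_*|+\mathcal I(w_0^{-X_0})\le\delta,\qquad\|\nabla w_0\|_2\le A_0,\qquad\|\beta(0)\|_*+\|w_0\|_*\le A,
$$
*then the solution exists for all $t\ge 0$ and satisfies (1) and (2) of Theorem 2.1.*

The wave $w_0$ need not be small. In our application it contains all the Cherenkov radiation.

**Proposition 2.4.** *Consider the solution with $g=0$ and data $(0,\bar v,\bar\beta)$. There are times $t_j\to\infty$ and a velocity $v_*$ with $|v_*|<1$ such that $v_{t_j}\to v_*$. The waves $f_j=y(t_j)^{-X_{t_j}}-Y^0_{v_{t_j}}$ satisfy $\sup_j\|\nabla f_j\|_2<\infty$ and $\mathcal I(f_j)\to0$.*

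**Proof of Theorem 2.1.** Take $A_0=1+\sup_j\|\nabla f_j\|_2$ and the corresponding $\delta$. Fix $j$ with $|v_{t_j}-v_*|+\mathcal I(f_j)\le\delta/2$. If $\varepsilon_0$ is small, continuous dependence on $[0,t_j]$ shows that the perturbed solution satisfies the hypotheses of Proposition 2.3 at time $t_j$. The bound $A$ is uniform as $\varepsilon_0\to0$, so we may also arrange that $\varepsilon_0\le g_0$. ∎

## 3. Proof of Proposition 2.3: Global Bounds

Angular regularity makes the quadratic terms harmless, as in [9]. However, a wave scattered by the particle at distance $r$ from the origin costs a factor $r^k$ in the norm of $k$ angular derivatives. We shall show that, conversely, $k$ angular derivatives yield a gain $r^{-k}$ along every slow path. For $k=3/4$ these estimates form a closed system.

All space-time norms are taken over an interval $[0,T]$, and constants do not depend on $T$. Let
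$$
[f](x)=\|f\|_{H^2(B(x,1))},\qquad [f]_1(x)=\|f\|_{H^1(B(x,1))},\qquad\varpi_h(x)=\min(1,h\langle x\rangle),
$$
with rotation-invariant Sobolev norms. In polar coordinates, let $\mathsf L^{s,q}=L^s(dt\,r^2dr;L^q(S^2))$. Put $\mathsf A=\mathsf L^{3,11/5}$, with dual $\mathsf A'=\mathsf L^{3/2,11/6}$. With $\epsilon=1/30$, define
$$
\|f\|_{\mathcal H}=\|U^\epsilon f\|_{H^2},\qquad\|e\|_\Lambda=\sup_{\Gamma\text{ slow}}\|e(t,\Gamma_t)\|_{L^2_t\cap L^\infty_t},\qquad\|f\|_{\mathcal S}=\|[f]\|_{\mathsf A}+\|[f]\|_\Lambda,
$$
$$
\|F\|_{\mathcal F}=\inf\Big\{\|[F']\|_{\mathsf A'}+\|[J]_1\|_{\mathsf A'}+\|[UF'']\|_{L^2_tL^{p'}_x}:\ F=F'+L^{-1}\nabla\cdot J+F''\Big\}.
$$
For a norm $\mathcal Z$, write $\|f\|_{\mathcal Z^\#}=\|f\|_{\mathcal Z}+\sup_R|R|^{-3/4}\|\delta_Rf\|_{\mathcal Z}$. The radiation and the acceleration will be measured in the norms
$$
\|f\|_{\mathcal X}=\|f\|_{\mathcal S^\#}+\sup_{0<h\le1}h^{-3/4}\|\varpi_h[f]\|_\Lambda,\qquad\|a\|_{\mathcal A}=\sup_{0<h\le1}h^{-3/4}\|\varpi_h(X_t)a\|_{L^2_t}.
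$$

**Lemma 3.1.** *If $i\partial_tw=Lw+F$, then*
$$
\|w\|_{L^\infty\mathcal H}\lesssim\|w(0)\|_{\mathcal H}+\|F\|_{\mathcal F},\qquad\|w\|_{\mathcal X}+\|Uw\|_{\mathcal X}\lesssim\|w(0)\|_{\mathcal H^\#}+\|F\|_{\mathcal F^\#}.
$$

Suppose that $X$ is slow. We write $b\in\mathcal B_s$ if $\|b(t)\|_{H^3(B(X_t+x,8))}\le e(x)$ for some time-independent $e\in L^s\cap L^\infty$. Then $\mathcal B_2\cdot\mathcal B_2\subset\mathcal B_{p'}\subset\mathcal B_2$.

**Lemma 3.2.** *Let $f\in\mathcal X$. The following statements hold, with the corresponding norm bounds.*

*(a) $Qf\in\mathcal X$, and $af\in\mathcal X$ whenever $a\in\mathcal X$ or $a\in\mathcal B_2$.*

*(b) If $a\in\mathcal X$ or $a\in\mathcal B_{p'}$, then $af$, $L^{-1}\partial_j(af)$ and $L^{-1}\partial_j(a\,\partial_if)$ belong to $\mathcal F^\#$.*

As in [4], the acceleration obeys a Volterra equation. Its kernel is the matrix given by
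$$
K(t,s)a=2\operatorname{Re}\big\langle Ue^{-i(t-s)L}(a\cdot\partial_vY^0_{v_s})^{X_s},\nabla W^{X_t}\big\rangle .
$$

**Lemma 3.3.** *There is $\delta_*\in(0,c-|v_*|)$ with the following property. If $|v_t-v_*|\le\delta_*$ on $[0,T]$ and $Ma(t)+\int_0^tK(t,s)a(s)\,ds=f(t)$, then $\|a\|_{L^2}\lesssim\|f\|_{L^2}$ and $\|a\|_{\mathcal A}\lesssim\|f\|_{\mathcal A}$.*

These lemmas are proven in Section 7 and in Appendices B and C.

### 3.1. The bootstrap

Put $w=y-Y_{v_t}^{X_t}$, $b=S_{v_t}^{X_t}$, $r=\beta-b$ and $\sigma=|b+r|^2-|b|^2$. Since a traveling wave exerts no force,
$$
i\partial_tw=Lw-i(\dot v\cdot\partial_vY_{v_t})^{X_t}+g\big(\mathcal N(b+r)-\mathcal N(b)\big), \tag{3.1}
$$
$$
r=Vw-\tfrac g2Q\sigma,\qquad M\dot v=\big\langle2Uw_1+g(1-Q)\sigma,\nabla W^{X_t}\big\rangle. \tag{3.2}
$$
Assume that on $[0,T]$
$$
|v_t-v_*|\le\delta_*,\qquad\|w\|_{\mathcal X}+\|Uw\|_{\mathcal X}\le C_1A,\qquad|g|\,\|\beta\|_\infty\le\tfrac14 . \tag{3.3}
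$$
The function $w$ is continuous in $H^2$ and locally bounded in $\|\cdot\|_*$. Hence it is continuous in $(H^2)^\#$. This norm dominates the fixed-time norms that enter $\mathcal X$; for the weighted one, use Lemma 3.1 at a single time. Thus the quantities in (3.3) are continuous in $T$, and (3.3) holds for small $T$ if $C_1$ is large. It remains to improve (3.3). Only constants written as $O_A$ may depend on $A$ and $C_1$.

*The nonlinearity.* By Lemma 2.2 and Sobolev's inequality in $(v,x)$, we have $b\in\mathcal B_2$ and $b_1,\nabla b,W^{X_t},\nabla W^{X_t}\in\mathcal B_{p'}$. By Lemma 3.2(a), the first equation in (3.2) can be solved for $r$ by contraction in $\mathcal X$. It has only one solution with $|g|\|b+r\|_\infty\le\frac14$. Hence $\|r\|_{\mathcal X}+\|\sigma\|_{\mathcal X}=O_A(1)$, which improves the last bound in (3.3).

Expand $\mathcal N(b+r)-\mathcal N(b)$ into monomials. In each, single out one factor $r$, namely the differentiated one if there is one. If the product of the other factors still contains $r$, it lies in $\mathcal X$. Otherwise it contains $b_1$, $\nabla b$, $W$, $\nabla W$ or two factors $b$, and it lies in $\mathcal B_{p'}$. By Lemma 3.2(b),
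$$
\|\mathcal N(b+r)-\mathcal N(b)\|_{\mathcal F^\#}=O_A(1). \tag{3.4}
$$

*The acceleration.* Composing $(a\cdot\partial_vY_v)^X$ with $R$ replaces $(a,v,X)$ by $(R^{-1}a,R^{-1}v,R^{-1}X)$. This changes $U(a\cdot\partial_vY_v)^X$ by $O(|a|\varpi_{|R|}(X))$ in $W^{6,p'}$. Therefore
$$
\|(\dot v\cdot\partial_vY_{v_t})^{X_t}\|_{\mathcal F}\lesssim\|\dot v\|_{L^2},\qquad\|(\dot v\cdot\partial_vY_{v_t})^{X_t}\|_{\mathcal F^\#}\lesssim\|\dot v\|_{\mathcal A}. \tag{3.5}
$$
For $Y-Y^0$ the same bounds hold with an extra factor $|g|$. Moreover $\|\langle f,\nabla W^{X_t}\rangle\|_{\mathcal A}\lesssim\|f\|_{\mathcal X}$, because $\varpi_h(X_t)\lesssim\langle x\rangle\varpi_h(X_t+x)$.

Inserting Duhamel's formula for (3.1) into (3.2), we obtain
$$
M\dot v_t+\int_0^tK(t,s)\dot v_s\,ds=2\operatorname{Re}\langle Ue^{-itL}w_0,\nabla W^{X_t}\rangle+\mathrm{Rem}(t),\qquad\|\mathrm{Rem}\|_{\mathcal A}\lesssim|g|\|\dot v\|_{\mathcal A}+O_A(g).
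$$
The first term on the right is $O(A)$ in $\mathcal A$ and $O(\delta)$ in $L^2$. For small $g_0$, Lemma 3.3 gives $\|\dot v\|_{\mathcal A}\lesssim A$, and then $\|\dot v\|_{L^2}\lesssim\delta$. By Lemma 3.1, (3.4) and (3.5),
$$
\|w\|_{\mathcal X}+\|Uw\|_{\mathcal X}\lesssim A,\qquad\|w-e^{-itL}w_0\|_{L^\infty\mathcal H}\lesssim\delta. \tag{3.6}
$$
This improves the second bound in (3.3) if $C_1$ is large.

*The velocity.* Let $B(f,h)=\operatorname{Re}\int U\xi\,\hat f\,\overline{\hat h}\,d\xi$. This form is invariant under $e^{-itL}$ and is bounded by $\|\nabla f\|_2\|\nabla h\|_2$. By (1.1), the total momentum
$$
\mathcal P=Mv+2\int\beta_1\nabla\beta_2=Mv+B(y,y)-g\int(Q|\beta|^2)\nabla\beta_2 \tag{3.7}
$$
is conserved. Let $\Pi_g(v)$ be its value on the traveling wave. Then
$$
\Pi_0'(v)=M+2\int\xi\otimes\xi\;U|\hat W|^2(L-v\cdot\xi)^{-3}\,d\xi\ \ge\ M .
$$
Hence $|\Pi_g(v)-\Pi_g(v')|\ge\frac M2|v-v'|$ for $|v|,|v'|\le c$ and small $g$. By (3.2),
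$$
\|r\|_s\le2\|Vw\|_s\lesssim\|w\|_{\mathcal H}\qquad(s=4,\infty), \tag{3.8}
$$
so the last term in (3.7) is $O_A(g)$. Thus
$$
\mathcal P=\Pi_0(v_t)+2B\big((Y^0_{v_t})^{X_t},w\big)+B(w,w)+O_A(g).
$$
By (3.6) and the bound on $\mathcal I$, the second term is $O(\delta)$ and the third is $B(w_0,w_0)+O(A_0\delta)$. It follows that $|v_t-v_*|\lesssim A_0\delta$. For small $\delta$ this improves the first bound in (3.3). The solution therefore exists for all $t\ge0$, and all the estimates hold with $T=\infty$.

## 4. Proof of Proposition 2.3: The Limit $t\to\infty$

The $\mathcal F$-norm over $[t,\infty)$ of the source in (3.1) tends to zero. By Lemma 3.1, $e^{itL}w(t)$ has a limit $w_+$ in $\mathcal H$. Approximate $w_+$ by functions whose Fourier transforms lie in $C_c^\infty(\mathbb R^3\setminus0)$, and use the dispersive estimate (7.1). This shows that $\|Vw\|_4$, $\|Vw\|_\infty$ and $B(Y_{v_t}^{X_t},w)$ tend to zero. By (3.8), so do $\|r\|_4$, $\|r\|_\infty$ and $\|\sigma\|_2$.

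The cubic term in (3.7) differs from its value on $b$ by
$$
-g\int Q\sigma\,\nabla\beta_2+g\int r_2\nabla Q|b|^2,
$$
which tends to zero. Hence $\mathcal P=\Pi_g(v_t)+B(w_+,w_+)+o(1)$. Consequently $v_t$ converges, and $|v_\infty|\le c<1$. This is (1).

Put $\beta_+=Ve^{-itL}w_+$. Since $\|Vf\|_{\mathcal E}=\|\nabla f\|_2$, statement (2) follows from (3.2) and the continuity of $v\mapsto S_v$. ∎

## 5. Proof of Proposition 2.4

In this section and the next, $g=0$. By symmetry the particle stays on the axis, which we take to be $\mathbb Re_1$; we identify $X_t$ and $v_t$ with their first components. The energy
$$
E=\tfrac M2v^2+\|\nabla y\|_2^2+2\operatorname{Re}\langle Uy,W^{X_t}\rangle
$$
is conserved, so $v$, $\|\nabla y\|_2$ and $\dot v$ are bounded. Moreover,
$$
y(t)=e^{-itL}y(0)-i\int_0^te^{-i(t-s)L}W^{X_s}\,ds. \tag{5.1}
$$
The idea that finite energy and a nonvanishing $\hat W$ force relaxation goes back to Komech, Kunze and Spohn; see [13].

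**Lemma 5.1.** *Let $t_j\to\infty$ and $v_{t_j}\to v_*$. Then $|v_*|\le1$, and $X_{t_j+s}-X_{t_j}\to sv_*$ locally uniformly in $s$.*

*Proof.* Let $\Gamma$ be a subsequential limit of these paths in $C^1_{\rm loc}$. Let $\hat\phi\in C_c^\infty(\mathbb R^3\setminus0)$. By (5.1) and (7.1), $e^{itL}y(t)$ converges, when tested against such functions, to some $y_+$ with $\nabla y_+\in L^2$. The functions $e^{it_jL}\phi^{X_{t_j}}$ tend weakly to zero. Pairing them with $y_+-y(0)$ and using dominated convergence, we get
$$
\int_{\mathbb R}ds\int e^{i(sL-\xi_1\Gamma_s)}\,\hat W\,\overline{\hat\phi}\,d\xi=0 .
$$
By (A), $\hat W\overline{\hat\phi}$ is an arbitrary test function. Off the axis, use $\kappa=\xi_1$, $\omega=L$ and the azimuth as coordinates; their range is $\omega>L(|\kappa|)$.

It follows that, for each $\kappa$, the Fourier transform of $s\mapsto e^{-i\kappa\Gamma_s}$ vanishes on $(L(|\kappa|),\infty)$. By complex conjugation it also vanishes on $(-\infty,-L(|\kappa|))$. Bernstein's inequality gives $|\kappa\dot\Gamma|\le L(|\kappa|)$ and $|\kappa\ddot\Gamma|\le L(|\kappa|)^2$. Letting $\kappa\to0$, we obtain $|\dot\Gamma|\le1$ and $\ddot\Gamma=0$. ∎

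**Lemma 5.2.** *The velocity $v_t$ converges neither to $1$ nor to $-1$.*

The proof occupies Section 6.

The set of limit points of $v_t$ is connected. By the two lemmas it contains a point $v_*=\lim v_{t_j}$ with $|v_*|<1$. The energy bounds $\|\nabla f_j\|_2$, so it remains to prove that $\mathcal I(f_j)\to0$.

Let $P$ be the sum of the $P_N$ with $N_0^{-1}\le N\le N_0$. As $N_0\to\infty$, we have $(1-P)\nabla W\to0$ in $W^{2,p'}$, and $(1-P)\nabla Y^0_u\to0$ in $L^2$ uniformly in $|u|\le c$. By (2.3), $\sup_j\mathcal I((1-P)f_j)\to0$.

Now fix $N_0$. On the support of $P$, the group velocity exceeds some $c_1>1$ by a positive margin. Let $\phi$ be $\nabla W$ or $\nabla Y_u^0$, and put $k(\tau,x)=\langle UPe^{-i\tau L}W,\phi^x\rangle$. Non-stationary phase gives $|k|+|\nabla_xk|\lesssim\langle\tau\rangle^{-4}$ for $|x|\le c_1\tau$. By (5.1), $\langle Ue^{-itL}Pf_j,\phi^{\Gamma_t}\rangle$ equals
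$$
-i\int_0^{t_j}k(t+s,\Gamma_t+X_{t_j}-X_{t_j-s})\,ds+i\int_0^\infty k(t+s,\Gamma_t+sv_{t_j})\,ds+O\big((t+t_j)^{-3/2}\big).
$$
Since $\limsup|v_t|\le1$, we have $|X_{t_j}-X_{t_j-s}|\le c_1s$ for all $s\le t_j$ once $j$ is large. By Lemma 5.1 and dominated convergence, the displayed expression is $o(1)\langle t\rangle^{-1}$, uniformly in $t$, $\Gamma$ and $u$. Hence $\mathcal I(Pf_j)\to0$. ∎

## 6. Proof of Lemma 5.2: Crossing the Sound Barrier

By reflection it suffices to exclude $v_t\to1$. Suppose that $X_t=t+z_t$ with $\dot z\to0$. We first show, by a maximum principle, that
$$
\dot z_t\le Ct^{-\gamma},\qquad\gamma:=\tfrac{11}{16}>\tfrac23. \tag{6.1}
$$
We then show that such a particle lacks the energy needed to complete the sonic traveling wave.

### 6.1. The memory kernel

Let $\Omega=L-\xi_1$ and
$$
G(\tau,x)=2\int U|\hat W|^2\sin(\tau\Omega-\xi_1x)\,d\xi,\qquad\mathcal K=-\partial_xG,\qquad\mathcal K^E=\mathcal K+\partial_\tau G .
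$$
Put $h(t)=E-\|\nabla y(t)\|_2^2$. By (5.1) and (7.1), with all kernels evaluated at $x=z_t-z_{t-\tau}$,
$$
M\ddot z_t=-F(t)+O(t^{-3/2}),\qquad F(t):=\int_0^t\mathcal K\,d\tau, \tag{6.2}
$$
$$
h(t)=\tfrac M2v_t^2-\int_0^tG\,d\tau+O(t^{-3/2}),\qquad\dot h(t)=-\int_0^t\mathcal K^E\,d\tau+O(t^{-3/2}). \tag{6.3}
$$
For large $t$, we have $|x|\le\tau/4$ for all $\tau\le t$. Set
$$
\alpha=(2/3)^{1/3},\quad\zeta=\alpha x\tau^{-1/3},\quad\Phi(\zeta)=\operatorname{Ai}(-\zeta),\quad\Psi=(\zeta\Phi)',\quad c_0=4\pi^2\alpha^4|\hat W(0)|^2>0 .
$$
We claim that, for $\tau\ge1$ and $|x|\le\tau/2$,
$$
|\partial_\tau^i\partial_x^jG|\lesssim\tau^{-2-i-j/3}\langle\zeta_+\rangle^{(2+3i+j)/2}\langle\zeta_-\rangle^{-1}. \tag{6.4}
$$
We also claim that, as $\tau\to\infty$,
$$
\tau^{7/3}\mathcal K\to-c_0\Psi(\zeta)\quad\text{and}\quad\tau^{7/3}\mathcal K^E\to-c_0\Psi(\zeta)\qquad\text{in }C^1_{\rm loc}(d\zeta). \tag{6.5}
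$$

Indeed, integration over the angles gives
$$
G=\frac{2\pi}{\tau+x}\int_{\mathbb R}\frac{\rho^2|\hat W(\rho)|^2}{\langle\rho\rangle}\Big(\cos\big(\tau(L-\rho)-\rho x\big)-\cos\big(\tau(L+\rho)+\rho x\big)\Big)d\rho,\qquad L=\rho\langle\rho\rangle .
$$
The second phase has no critical point and contributes $O(\tau^{-\infty})$, with all derivatives. In the first term, $\partial_x$ produces a factor $\rho$ or $O(1/\tau)$, while $\partial_\tau$ produces $L-\rho=\rho^3/(1+\langle\rho\rangle)$ or $O(1/\tau)$.

Substitute $\rho=\alpha\tau^{-1/3}\eta$; the phase then tends to $\eta^3/3-\zeta\eta$. For $\zeta\le-1$, integrate by parts repeatedly. For $\zeta\ge-1$, do so in the region $|\eta|\gg\langle\zeta\rangle^{1/2}$. In the remaining region $\rho$ is bounded, and van der Corput's lemma applies because $L'''=3\langle\rho\rangle^{-5}$. This proves (6.4). It also justifies passing to the limit, which gives (6.5) because $\int\eta^2\cos(\eta^3/3-\zeta\eta)\,d\eta=2\pi\zeta\Phi(\zeta)$.

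Let $a_0=\Phi(0)>0$ and $a_1=\Phi'(0)>0$. Then $\Psi(0)=a_0$ and $\Psi'(0)=2a_1$. Also $\Psi(-s)=\operatorname{Ai}(s)+s\operatorname{Ai}'(s)<a_0$ for $s>0$. By (6.4) and (6.5), there are therefore $\tau_0\geq 1$ and $\zeta_0>0$ such that
$$
\mathcal K(\tau,x)-\mathcal K(\tau,\bar x)\gtrsim\tau^{-7/3}\min\big(1,\tau^{-1/3}(\bar x-x)\big) \tag{6.6}
$$
whenever $\tau\ge\tau_0$, $0\le\bar x\le\zeta_0\tau^{1/3}$ and $-\tau/2\le x\le\bar x$. The same inequality holds for $\mathcal K^E$.

### 6.2. Proof of (6.1)

Suppose that (6.1) fails. Then there is a sequence of times $t\to\infty$ at which $\delta:=\dot z_t>0$ and $\dot z_s\le\delta(t/s)^\gamma$ for $0<s\le t$. All limits below are taken along this sequence.

Define the comparison path by $\dot{\bar z}_s=\delta(t/s)^\gamma$ and $\bar z_t=z_t$, and put $u=z-\bar z$. On $(0,t]$, the function $u$ is nonnegative and nonincreasing, and $u(t)=\dot u(t)=0\le\ddot u(t)$. Set
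$$
\kappa=\alpha\delta t^{2/3},\qquad\mu=t^{-4/3}(1+\kappa^2)\to0,\qquad m(\theta)=\frac1\theta\int_{1-\theta}^1s^{-\gamma}ds .
$$
Then $\bar x:=\bar z_t-\bar z_{t-\tau}=\delta\tau\,m(\tau/t)$ and $x=\bar x-u(t-\tau)$. Since $\delta/t+t^{-3/2}=o(\mu)$,
$$
M\ddot u(s)=-F(s)+o(\mu)\qquad\text{for }t-s\text{ bounded}. \tag{6.7}
$$
In particular, $F(t)\le o(\mu)$.

*Step 1: the least possible friction.* Define $\mathcal K_*(\tau,\bar x)=\min_{-\tau/2\le x\le\bar x}\mathcal K(\tau,x)$ for $\tau\ge\tau_0$, and $\mathcal K_*=\mathcal K$ for $\tau<\tau_0$. Let $F_*=\int_0^t\mathcal K_*(\tau,\bar x)\,d\tau$. We compare $F_*$ with the golden-rule friction at the constant speed $v=1+\delta$. Abel summation gives
$$
\int_0^\infty\mathcal K(\tau,\delta\tau)\,d\tau=\frac{4\pi^2}{v^2}\int_0^{\sqrt{v^2-1}}\rho^3|\hat W|^2d\rho=\tfrac94c_0\kappa^2t^{-4/3}+o(\mu).
$$
Subtract this integral from $F_*$. The range $\tau\le\tau_0$ contributes $O(\delta/t)$. In the rest, substitute $\tau=\mu^{-3/4}\sigma$ and divide by $\mu$.

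The integrand is then $O(\sigma^{-4/3})$ for large $\sigma$, by (6.4). It is $O(\sigma^{-2/3})$ for small $\sigma$, because there $\mathcal K_*=\mathcal K$ and $m-1\lesssim\tau/t\le\sigma$. By (6.5) and dominated convergence, $F_*=c_0t^{-4/3}\Theta(\kappa)+o(\mu)$, where
$$
\Theta(\kappa)=\tfrac94\kappa^2-\int_0^1\frac{\Psi^*(\kappa m(\theta)\theta^{2/3})-\Psi(\kappa\theta^{2/3})}{\theta^{7/3}}\,d\theta+\int_1^\infty\frac{\Psi(\kappa\theta^{2/3})}{\theta^{7/3}}\,d\theta
$$
and $\Psi^*(\zeta)=\sup_{\zeta'\le\zeta}\Psi(\zeta')$. In Appendix D we prove that
$$
\Theta(\kappa)\ge\tfrac34a_0+0.03\,\kappa^2\qquad(\kappa\ge0). \tag{6.8}
$$
Thus $F_*\gtrsim\mu$.

Let $\bar F(s)$ be the friction (6.2) computed for the path $\bar z$. The same argument, with $\Psi$ in place of $\Psi^*$, shows that $\bar F(s)=O(\mu)$ and $\bar F(s)-\bar F(t)=o(\mu)$ for $t-s$ bounded.

Put $\varepsilon=u(t-\tau_0)$. Let $\tau_*$ be a small fixed multiple of $\mu^{-3/4}$, so that (6.6) applies for $\tau_0\le\tau\le\tau_*$. The integrand of $F(t)-F_*$ is $O(\varepsilon)$ for $\tau\le\tau_0$ and nonnegative for $\tau\ge\tau_0$. Since $F(t)\le o(\mu)$, we conclude that
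$$
\mu+\int_{\tau_0}^{\tau_*}\omega(\tau)\,d\tau\lesssim\varepsilon,\qquad\omega(\tau):=\tau^{-7/3}\min\big(1,\tau^{-1/3}u(t-\tau)\big). \tag{6.9}
$$
In particular $\varepsilon>0$. By monotonicity, $u(s)=O(\varepsilon)$ for $t-s$ bounded.

*Step 2: a linear limit.* Fix $\sigma_0\ge\tau_0$ and $\tau_1\ge2\sigma_0$, and let $s\in[t-\sigma_0,t]$. Then $F(s)-\bar F(s)$ is the integral over $s'\in[0,s]$ of
$$
\mathcal K\big(s-s',\bar z_s-\bar z_{s'}+u(s)-u(s')\big)-\mathcal K(s-s',\bar z_s-\bar z_{s'}).
$$
For $s'\ge t-\tau_1$, this equals $k(s-s')(u(s)-u(s'))+o(\varepsilon)$, where $k(\tau)=\partial_x\mathcal K(\tau,0)$.

Consider next $\tau:=t-s'\ge\tau_1$. By (6.4), $|\partial_x\mathcal K|\lesssim\tau^{-4/3}$. So deleting $u(s)$ from the argument changes the integral by $O(\varepsilon\tau_1^{-1/3})$. Extend $\omega$ by $\omega(\tau)=\tau_*^{-1}\tau^{-4/3}$ for $\tau>\tau_*$; by (6.9), its integral over $\tau\geq\tau_0$ is still $O(\varepsilon)$. By (6.4), the integrand without $u(s)$ is $O(\omega(\tau))$. Its $s$-derivative, which involves $(\partial_\tau+\dot{\bar z}_s\partial_x)\mathcal K$, is $O(\omega(\tau)/\tau_1)$.

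This part of the integral is therefore $O(\varepsilon)$, and its oscillation in $s$ is $O(\varepsilon\tau_1^{-1/3})$. The constants may depend on $\sigma_0$ but not on $\tau_1$.

By (6.7), a subsequence of $u(t+\cdot)/\varepsilon$ converges in $C^1_{\rm loc}(-\infty,0]$ to a function $u_\infty\ge0$. By (6.9) and Fatou's lemma,
$$
u_\infty(0)=\dot u_\infty(0)=0,\qquad u_\infty(-\tau_0)=1,\qquad\int_{-\infty}^0\langle s\rangle^{-8/3}u_\infty\,ds<\infty. \tag{6.10}
$$
Letting $\tau_1\to\infty$, we obtain
$$
M\ddot u_\infty(s)+\int_0^\infty k(\tau)\big(u_\infty(s)-u_\infty(s-\tau)\big)d\tau=\text{const}\qquad(s<0). \tag{6.11}
$$

*Step 3: a Liouville argument.* The Laplace symbol of (6.11) is
$$
D(\lambda)=M\lambda^2+\int_0^\infty k(\tau)(1-e^{-\lambda\tau})\,d\tau=\lambda^2\Big(M+2\int\frac{\xi_1^2\,U|\hat W|^2}{\Omega(\lambda^2+\Omega^2)}\,d\xi\Big).
$$
It has no zeros with $\operatorname{Re}\lambda\ge0$ and $\lambda\ne0$; see Appendix C. The second formula shows that $D'(0)=0$. By (6.5), $\tau^{8/3}k(\tau)$ has a nonzero limit. Hence $D(\lambda)\sim C\lambda^{5/3}$ at $0$, with $C\neq0$. By (6.4), $|\lambda^jD^{(j)}(\lambda)|\lesssim\langle\lambda\rangle^2$.

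For a large integer $l$, the function $(\lambda/(1+\lambda))^l/D(\lambda)$ is therefore the Laplace transform of a kernel on $[0,\infty)$ that is $O(\langle\tau\rangle^{-3})$ and has integral zero. Convolve (6.11) with this kernel; all integrals converge by (6.10). We get $\partial_s^l(1+\partial_s)^{-l}u_\infty=0$, so $u_\infty$ is a polynomial. No polynomial satisfies (6.10). This proves (6.1).

### 6.3. The energy balance

By (6.1), $\zeta_+\lesssim\tau^{2/3}t^{-\gamma}\lesssim1$ along the trajectory. By (6.3) and (6.4), $h$ has a limit $h_\infty$, and
$$
|h(t)-h_\infty|\lesssim|\dot z_t|+\int_0^t\langle t-s\rangle^{-4/3}|\dot z_s|\,ds+t^{-1}.
$$
For large $T$, let $\chi_t=\min(t/T,1)$ and $Z=T^{-2}\int_0^Tt|\dot z_t|\,dt$. Multiply the equation for $\dot h$ by $\chi^2$ and integrate by parts. Since $\dot z\to0$, the last bound gives
$$
\lim_{T'\to\infty}\iint_{0<s<t<T'}\chi_t^2\,\mathcal K^E(t-s,z_t-z_s)\,ds\,dt\le CZ+o(T^{-1/3}). \tag{6.12}
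$$
We write $\chi_t^2=\chi_t\chi_s+\chi_t(\chi_t-\chi_s)$ and split the left side into three parts.

(i) The part containing $\chi_t\chi_s$ equals $\|\nabla\int_0^{T'}\chi_se^{-i(T'-s)L}W^{X_s}ds\|_2^2$. After translation by $-X_{T'}$, the Fourier transform of this integral converges to $-i\hat W/\Omega$ as a distribution on $\mathbb R^3\setminus0$. Hence the lower limit of this part is at least
$$
E_*:=\int|\xi|^2|\hat W|^2\Omega^{-2}d\xi=4\pi\int_0^\infty|\hat W(\rho)|^2d\rho=-\frac12\int_0^\infty\tau\,\mathcal K^E(\tau,0)\,d\tau .
$$
The last identity follows by Abel summation.

(ii) In the remaining integral, first replace the kernel by $\mathcal K^E(t-s,0)$. The result is
$$
\int_0^\infty\mathcal K^E(\tau,0)\Big(\frac\tau2+T\,q(\tau/T)\Big)d\tau,\qquad q(\theta)=\tfrac12(1-\theta)\min(\theta^2,1).
$$
We have $\int_0^\infty\theta^{-7/3}q\,d\theta=-\frac{27}{40}$. By (6.5), this part equals $-E_*+\big(\frac{27}{40}c_0a_0+o(1)\big)T^{-1/3}$.

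(iii) There remains the integral of $\mathcal K^E(\tau,x)-\mathcal K^E(\tau,0)$ against the weight $\chi_t(\chi_t-\chi_{t-\tau})\ge0$. The weight equals $t\tau/T^2$ for $t\le T$. Bounded times $t$ contribute $O(T^{-2})$, and the range $\tau\le\tau_0$ contributes at least $-CZ-O(1/T)$.

For $\tau\ge\tau_0$, (6.4) and (6.6) bound the difference of the kernels from below by
$$
C^{-1}\tau^{-7/3}\min(1,\tau^{-1/3}x_-)-C\tau^{-5/3}t^{-\gamma}.
$$
The second term contributes $O(T^{1/3-\gamma})=o(T^{-1/3})$. In the first, keep only $t\le T$ and $\tau\le\tau_1$, with $\tau_1$ fixed. For large $t$ the minimum is then $\tau^{-1/3}x_-$, and $x_-\ge\int_{t-\tau}^t|\dot z|-C\tau t^{-\gamma}$ by (6.1). So the first term contributes at least $C^{-1}(\tau_1^{1/3}-\tau_0^{1/3})Z-o(T^{-1/3})$.

For large $\tau_1$, this absorbs all the terms $CZ$. Then (6.12) yields $\frac{27}{40}c_0a_0\le o(1)$, which is false. This proves Lemma 5.2. ∎

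## 7. Proof of Lemma 3.1

Convolution with a finite radial measure is bounded on $\mathsf L^{s,q}$. To see this, write the angular norm as an integral over rotations and use Minkowski's inequality. Hence $U$ is bounded on $\mathcal F^\#$, and it suffices to estimate $w$.

The same observation shows that passing from $f$ to $\tilde f(x)=\|f\|_{L^2(B(x,1))}$ is bounded on $\mathsf A$. By duality, $\|f\|_{\mathsf A'}\lesssim\|\tilde f\|_{\mathsf A'}$. We also use that $\|[f]\|_{L^s}\lesssim\|[f]\|_{L^q}$ for $s\ge q$.

### 7.1. Unweighted estimates

The kernel of $e^{-i\tau L}P_N$ is a multiple of $\int e^{-i\tau L}\frac{\sin\rho r}{\rho r}\chi(\rho/N)\rho^2d\rho$, where $\chi$ is the dyadic cutoff. Its phase is non-stationary unless $r\approx\langle N\rangle|\tau|$, and $L''\approx\min(N,1)$. Van der Corput's lemma gives
$$
\|e^{-i\tau L}P_N\|_{L^1\to L^\infty}\lesssim\begin{cases}N^3\langle N\tau\rangle^{-1}\langle N^3\tau\rangle^{-1/2},&N\le1,\\|\tau|^{-3/2},&N\ge1.\end{cases} \tag{7.1}
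$$
Interpolate with the $L^2$ bound and sum over $N$, using the Littlewood–Paley inequality for $N\ge1$. For large $\tau$ the dominant frequency is $N=|\tau|^{-1/3}$, and we obtain
$$
\|[U^{-a}e^{-i\tau L}f]\|_{L^p}\lesssim\langle\tau\rangle^{-(5-a-10/p)/3}\|[f]\|_{L^{p'}}\qquad(1\le a\le2-2\epsilon). \tag{7.2}
$$
The same bound holds with $\tilde f$ in place of $[f]$. The decay exponent exceeds $5/4$ for $a=1$, and it exceeds $1$ for $a=2-2\epsilon$. By the $TT^*$ argument,
$$
\|[e^{-itL}f]\|_{L^2_tL^p_x}\lesssim\|U^{1-\epsilon}f\|_{H^2}. \tag{7.3}
$$

Next we use the spherically averaged Strichartz estimate of Guo, Hani and Nakanishi [9, §2]. It states that, for $14/5<s<3$,
$$
\|e^{-itL}P_Nf\|_{\mathsf L^{s,2}}\lesssim\|f\|_2\times\begin{cases}N^{7/2-10/s},&N\le1,\\N^{3/2-5/s},&N\ge1.\end{cases}
$$
Take $s=29/10$ and interpolate, with weight $29/39$, with the $L^{10/3}_{t,x}$ Strichartz estimate that follows from (7.1). This gives a bound $\min(N^{1/26},N^{-1/6})$ in $\mathsf L^{3,78/35}\subset\mathsf A$. Since $\epsilon<1/26$, it follows that $\|e^{-itL}f\|_{\mathsf A}\lesssim\|U^\epsilon f\|_2$. Together with (7.3), this yields $\|e^{-itL}f\|_{\mathcal S}\lesssim\|f\|_{\mathcal H}$.

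By duality, $\|\int_Ie^{isL}F\,ds\|_{\mathcal H}\lesssim\|F\|_{\mathcal F}$ for every interval $I$. This is the first assertion of the lemma. The Christ–Kiselev lemma [1] allows truncation to $s<t$ whenever the time exponent of the source is smaller than that of the solution. The only remaining case is the passage from $F''$ to $L^2_tL^p_x$, and it follows from (7.2) with $a=1$. Thus
$$
\|w\|_{\mathcal S}\lesssim\|w(0)\|_{\mathcal H}+\|F\|_{\mathcal F}.
$$
Applying this also to $\delta_Rw$ bounds $\|w\|_{\mathcal S^\#}$.

### 7.2. The trace on a slowly moving sphere

Let $j_\ell$ be a spherical Bessel function. Suppose that $|\dot r_t|\le c$ and $Nr_t\ge K_0(\ell+1)$, where $K_0=K_0(c)$ is large. We claim that
$$
\Big\|\int e^{-itL(\rho)}\rho r_t\,j_\ell(\rho r_t)\,\chi(\rho/N)\phi(\rho)\,d\rho\Big\|_{L^2_t}\lesssim\langle N\rangle^{-1/2}\|\phi\|_{L^2(d\rho)}. \tag{7.4}
$$
Write $xj_\ell(x)=m(x)\cos\vartheta(x)$ in terms of modulus and phase. Then $\vartheta'=m^{-2}$, and by [15, §10.49]
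$$
m(x)^2=\sum_{i=0}^\ell4^{-i}\binom{2i}i\frac{(\ell+i)!}{(\ell-i)!}\,x^{-2i}.
$$
The $i$-th coefficient is at most $(\ell+1)^{2i}$. So in our range, $m-1$ and $\vartheta'-1$ are $O(K_0^{-2})$, together with their derivatives under $x\partial_x$.

Split the cosine into exponentials. The kernel of $TT^*$ for each piece has the phase
$$
(t-s)L(\rho)\pm\rho\int_{r_s}^{r_t}\vartheta'(\rho r)\,dr .
$$
Since $L'\ge\langle\rho\rangle$ and $c<1$, the $\rho$-derivative of this phase has size $\langle N\rangle|t-s|$. Further applications of $\rho\partial_\rho$ obey the same upper bound. Two integrations by parts bound the kernel by $N\langle N\langle N\rangle(t-s)\rangle^{-2}$, and Schur's test proves (7.4).

### 7.3. The weighted estimate

For dyadic $\lambda\ge1$, let $A_\lambda f$ be the average of $f\circ R$ over $SO(3)$ with probability density proportional to $(\sin(\lambda\vartheta/2)/\sin(\vartheta/2))^6$. These operators commute with one another and with $L$. The range of $A_\lambda$ contains only spherical harmonics of degree at most $3\lambda$. The mean of $|R|$ is $O(1/\lambda)$, so for every rotation-invariant norm
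$$
\|(1-A_\lambda)f\|_{\mathcal Z}\lesssim\lambda^{-3/4}\|f\|_{\mathcal Z^\#}. \tag{7.5}
$$
We claim that, for $\varrho\geq1$ and $\eta:=\lambda/\varrho$,
$$
\|1_{|x|\ge\varrho}[A_\lambda w]\|_\Lambda\lesssim\min(1,\eta^{9/10})\big(\|w(0)\|_{\mathcal H}+\|F\|_{\mathcal F}\big). \tag{7.6}
$$
By §7.1 we may assume that $\eta$ is small. Fix a slow path $\Gamma$.

First let $w=e^{-itL}f$. By (7.3) and Bernstein's inequality, the frequencies below $C\eta$ contribute $O(\eta^{1-2\epsilon})\|f\|_{\mathcal H}$. For the other frequencies, recall that a function $\phi$ of degree $O(\lambda)$ satisfies $\|\phi\|_{L^\infty(S^2)}\lesssim\lambda\|\phi\|_{L^2(S^2)}$. Hence, if $|\Gamma_t|\ge\varrho$,
$$
\|\phi\|^2_{L^2(B(\Gamma_t,1))}\lesssim\eta^2\int_{|\Gamma_t|-1}^{|\Gamma_t|+1}\|r\phi(r\,\cdot)\|^2_{L^2(S^2)}\,dr .
$$
Apply this to the derivatives of order at most 2 of $A_\lambda P_{\ge C\eta}w$. For the $L^\infty_t$ norm, this gives $\eta^{1-\epsilon}\|f\|_{\mathcal H}$ at once. For the $L^2_t$ norm, expand in spherical harmonics and use (7.4) with $r_t=\max(|\Gamma_t|,\varrho)+b$, $|b|\le1$. The result is
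$$
\sum_{N\ge C\eta}\eta\,\langle N\rangle^{-1/2}\|P_Nf\|_{H^2}\lesssim\eta^{1-\epsilon}\|f\|_{\mathcal H}.
$$
So (7.6) holds for free waves, with $\eta^{14/15}$ in place of $\eta^{9/10}$.

In the presence of a source, the $L^\infty_t$ bound follows from the bound in $L^\infty\mathcal H$. The $L^2_t$ bound for the parts $F'$ and $J$ follows from the Christ–Kiselev lemma.

For $F''$, decompose $\{s<t\}$ into Whitney squares. The projections of the squares of side $2^j$ onto each axis have bounded overlap. On each square the operator factors through $\mathcal H$, so its norm is $O(\eta^{14/15})$. By (7.2), it is also $O(\min(2^j,2^{-j/4}))$. Summing over $j$ gives $\eta^{14/15}\log(1/\eta)$, which proves (7.6).

Finally, write
$$
w=A_1w+\sum_{\lambda\ge2}\big(A_\lambda(1-A_{\lambda/2})-A_{\lambda/2}(1-A_\lambda)\big)w ,
$$
and normalize $\|w(0)\|_{\mathcal H^\#}+\|F\|_{\mathcal F^\#}=1$. By (7.5) and (7.6),
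$$
\|1_{|x|\ge\varrho}[w]\|_\Lambda\lesssim\sum_\lambda\lambda^{-3/4}\min\big(1,(\lambda/\varrho)^{9/10}\big)\lesssim\varrho^{-3/4}.
$$
Since $\varpi_h\lesssim h+\sum h\varrho\,1_{|x|\ge\varrho}$, with the sum over dyadic $\varrho\in[1,1/h]$, we get $\|\varpi_h[w]\|_\Lambda\lesssim h^{3/4}$. ∎

## Appendix A. Proof of Lemma 2.2

On a bounded set in $H^8$ and for small $g$, the second equation in (2.1) determines $\beta$ as a smooth function $\beta(y)$. The profile must solve
$$
Y=-(L+iv\cdot\nabla)^{-1}\big(W+g\mathcal N(\beta(Y))\big). \tag{A.1}
$$
Every term of $\mathcal N$ contains at least two factors, and $L^{-1}\nabla$ has order $-1$. So $\mathcal N$ maps $H^8$ smoothly into $W^{8,p'}$.

For $|v|\le c$, we have $L-v\cdot\xi\approx|\xi|\langle\xi\rangle$. By the Hausdorff–Young inequality, the inverse in (A.1) maps $W^{8,p'}$ into $H^8$. Its product with $U$ is a Mikhlin multiplier. Both statements also hold for the derivatives in $v$. The contraction principle now gives $Y_v$ and $S_v=\beta(Y_v)$, with the stated regularity.

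Uniqueness implies covariance under rotations, and also that $S_v(-x)=\overline{S_v(x)}$. Thus $n$ is even, and the force $2\int n\nabla W$ vanishes. ∎

## Appendix B. Proof of Lemma 3.2

We have the pointwise bounds
$$
[af]\lesssim[a][f],\qquad[a\,\partial f]_1\lesssim[a][f],\qquad[\delta_R\partial f]_1\lesssim[\delta_Rf]+|R|\,[f]\circ R .
$$
Commuting $\delta_R$ with $L^{-1}\partial_j$ likewise produces only a term of the same type with a factor $O(|R|)$. Since $\Lambda$ controls the supremum norm, the product rule for $\delta_R$ shows that $\mathcal X$ is an algebra.

The kernel of $Q$ is radial and decays exponentially, and $\varpi_h(x)\lesssim\langle x'\rangle\varpi_h(x-x')$. So $Q$ is bounded on $\mathcal X$.

Let $f\in\mathcal X$ and $e=[f]$, so that $|\delta_Re|\le[\delta_Rf]$. By (7.5), $(A_\lambda-A_{\lambda/2})e$ is $O(\lambda^{-3/4})$ in $\mathsf A$. Bernstein's inequality on $S^2$, from $L^{11/5}$ to $L^{11}$, costs $\lambda^{8/11}$. Since $\frac8{11}<\frac34$, we have $\|[f]\|_{\mathsf L^{3,11}}\lesssim\|f\|_{\mathcal X}$. Hölder's inequality gives $\mathsf A\cdot\mathsf L^{3,11}\subset\mathsf A'$. Placing the factor that carries $\delta_R$ in $\mathsf A$ proves (b) for $a\in\mathcal X$.

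Now let $a\in\mathcal B_s$ have majorant $e$, and let $h=|R|$. Then
$$
[\delta_Ra](x)\lesssim\varpi_h(x)\big(e(x-X_t)+e(Rx-X_t)\big).
$$
This is trivial if $h\langle x\rangle\ge1$; otherwise, integrate along the rotation. The paths $R^{-1}(X_t+x)$ are slow. By Fubini's theorem and Minkowski's inequality, every function $d\ge0$ satisfies
$$
\|e(Rx-X_t)\,d\|_{L^3_{t,x}}\le\|e\|_3\|d\|_\Lambda,\qquad\|e(Rx-X_t)\,d\|_{L^2_tL^{p'}_x}\le\|e\|_{p'}\|d\|_\Lambda .
$$
We use these inequalities with $d=[f]$, $[\delta_Rf]$ and $\varpi_h[f]$. The first gives (a), since $L^3_{t,x}\subset\mathsf A$.

The second gives (b), with the terms placed in the component $F''$. Here we use that $UL^{-1}\partial_j=Q\partial_j$ maps locally $H^1$ functions to locally $H^2$ functions and has an exponentially decaying kernel. ∎

## Appendix C. Proof of Lemma 3.3

Let $\tau=t-s$ and $\tilde v=(X_t-X_s)/\tau$. Then
$$
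K(t,s)=2\int\xi\otimes\xi\,\frac{U|\hat W|^2}{(L-v_s\cdot\xi)^2}\,\sin\big(\tau(L-\tilde v\cdot\xi)\big)\,d\xi .
$$
In polar coordinates, the amplitude is $\rho^3$ times a smooth, rapidly decreasing function on $[0,\infty)$. The radial derivative of the phase is at least $(1-c)\tau$. Integration by parts, as in [4], bounds $K$ and its first derivatives in $v_s$ and $\tilde v$ by $C\langle\tau\rangle^{-4}$. If $K_*(\tau)$ denotes the kernel with $v_s=\tilde v=v_*$, then
$$
|K(t,s)-K_*(t-s)|\lesssim\delta_*\langle t-s\rangle^{-4}. \tag{C.1}
$$

With $\Omega=L-v_*\cdot\xi$, the Laplace transform of $K_*$ is
$$
\tilde K_*(\lambda)=2\int\xi\otimes\xi\,\frac{U|\hat W|^2}{\Omega(\lambda^2+\Omega^2)}\,d\xi .
$$
For $\lambda\ge0$, this matrix is nonnegative. For nonreal $\lambda$ with $\operatorname{Re}\lambda>0$, its imaginary part is definite. For $\lambda=i\nu\ne0$, its imaginary part is a nonzero multiple of
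$$
\int_{\Omega=|\nu|}\xi\otimes\xi\;U|\hat W|^2\,|\nabla\Omega|^{-1}\,dS,
$$
which is definite by (A). Condition (A) plays the same role in [12]. For $\lambda\neq0$ the argument also applies to $v_*=e_1$ and to the $(1,1)$ entry, as was used in §6.2.

Thus $M+\tilde K_*$ is invertible on $\operatorname{Re}\lambda\ge0$. By the Paley–Wiener–Gelfand theorem [8, Ch. 2, §4], the inverse of $M+K_**$ is $M^{-1}$ plus convolution with a kernel in $L^1([0,\infty),\langle\tau\rangle d\tau)$. Since $\varpi_h(X_t)\lesssim\langle t-s\rangle\varpi_h(X_s)$, this inverse is bounded on $L^2(\varpi_h(X_t)^2dt)$, uniformly in $h$. For small $\delta_*$, (C.1) is a small perturbation on these spaces. ∎

## Appendix D. Proof of (6.8)

We use the following standard facts about $\Phi(\zeta)=\operatorname{Ai}(-\zeta)$ [15, Ch. 9]:

- $\Phi''=-\zeta\Phi$ and $\int_0^\infty\Phi=\frac23$.
- $a_1=0.2588\ldots$, $\Phi(1)=0.53556\ldots$ and $\Phi'(1)=0.01016\ldots$.
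- The first zeros of $\Phi$ are $2.338\ldots$ and $4.087\ldots$; those of $\Phi'$ are $1.018\ldots$ and $3.248\ldots$.

Let $\Xi=\Psi-a_0-2a_1\zeta$. Differentiation shows that
$$
\zeta^{-3}\Xi=-\tfrac32\Phi-\Big(\frac\Xi{2\zeta^2}+\frac{\Phi'-a_1}\zeta\Big)'.
$$
Hence $\int_0^\infty\zeta^{-3}\Xi\,d\zeta=-1$, and so $\int_0^\infty\theta^{-7/3}\Xi(\kappa\theta^{2/3})\,d\theta=-\frac32\kappa^2$.

Up to its first zero, $\Phi$ is concave, so there $\Psi=\Phi+\zeta\Phi'\le a_0+2a_1\zeta$. From that zero up to $3.2$, both $\Phi$ and $\Phi'$ are nonpositive, so the same bound holds.

For larger $\zeta$, put $f=\zeta^{1/4}\Phi$ and $s=\frac23\zeta^{3/2}$. Then $f_{ss}+(1+\frac5{36s^2})f=0$. So $f_s^2+(1+\frac5{36s^2})f^2$ is nonincreasing, and at $\zeta=1$ it is less than $0.4$. Since $\Psi=\frac34\zeta^{-1/4}f+\zeta^{5/4}f_s$, we obtain $|\Psi|\le0.64\,\zeta^{5/4}$ for $\zeta\ge3.2$. Therefore, for $\zeta\ge0$,
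$$
\Psi^*\le a_0+2a_1\zeta+\Xi^*,\qquad\Xi^*:=\big(0.64\,\zeta^{5/4}-0.5\,\zeta\big)1_{\zeta\ge3.2},\qquad\int_0^\infty\zeta^{-3}\Xi^*d\zeta<0.201 .
$$
Inserting this into the definition of $\Theta$ gives
$$
\Theta(\kappa)\ge\tfrac34a_0+\tfrac34\kappa^2+2a_1\kappa\Big(\tfrac32-\int_0^1\theta^{-5/3}(m-1)\,d\theta\Big)-\int_0^1\theta^{-7/3}\,\Xi^*(\kappa m\theta^{2/3})\,d\theta .
$$
For $j\ge1$, the $j$-th Taylor coefficient of $m$ is at most $\gamma/(j+1)$. The first integral is thus at most
$$
\gamma\sum_{j\ge1}\frac1{(j+1)(j-2/3)}\le\gamma\Big(\frac32+\sum_{j\ge2}j^{-2}\Big)<\frac32 .
$$
For the second integral, note that $1\le m\le3.2$. Jensen's inequality, applied to $s^{-2}$, gives $m^2\le(1-\theta)^{-\gamma}=(\theta m)'$. Hence the variable $\zeta=\kappa m\theta^{2/3}$ satisfies $d\log\zeta/d\log\theta\ge m-\frac13$. The second integral is therefore at most
$$
\kappa^2\max_{1\le m\le3.2}\frac{m^2}{m-1/3}\int_0^\infty\zeta^{-3}\Xi^*d\zeta\le3.58\cdot0.201\,\kappa^2\le0.72\,\kappa^2 .
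$$
This proves (6.8). ∎
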